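\documentclass{article}

\usepackage{amssymb,amsmath}

\begin{document}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\def\R{{\mathbb R}}
\def\Z{{\mathbb Z}}
\def\T{{\mathbb T}}
\def\g{{\mathfrak g}}
\def\ham{{\mathfrak{ham}}}
\def\Symp{\mathrm{Symp}}
\def\Ham{\mathrm{Ham}}
\def\Diff{\mathrm{Diff}}
\def\SDiff{\mathrm{SDiff}}
\def\Ad{\mathrm{Ad}}
\def\Hom{\mathrm{Hom}}
\def\Lie{\mathrm{Lie}}
\def\Ger{\mathrm{Ger}}
\def\Tot{\mathrm{Tot}\,}
\def\mes{\mathrm{mes}}
\def\sm{\mathrm{sm}}
\def\cA{\mathcal A}
\def\cB{\mathcal B}
\def\bs{{\boldsymbol\sigma}}
\def\la{\langle}
\def\ra{\rangle}
\def\phi{\varphi}
\def\epsilon{\varepsilon}
\def\kv{{\hfill$\square$}}
\def\SS{\smallskip}

\numberwithin{equation}{section}
\newcounter{punct}[section]
\renewcommand{\thepunct}{\thesection.\arabic{punct}}
\def\punct{\refstepcounter{punct}{\arabic{section}.\arabic{punct}.  }}

\newtheorem{theorem}{Theorem}[section]
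\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\begin{center}
{\Large\bf Measurable cohomology\\ of groups of symplectomorphisms}
\end{center}

\bigskip

{\small We prove that the measurable cohomology of the group of
symplectomorphisms of a closed manifold coincides with its smooth
cohomology in all degrees. The same holds for the groups of
Hamiltonian, of volume preserving, and of all diffeomorphisms.
As an application, we classify the measurable central extensions of
groups of Hamiltonian diffeomorphisms, and of the group of
symplectomorphisms of a surface of genus $\ge 3$.}

\bigskip

\section{Formulation of results}

In \cite{Ner}, a canonical 2-cocycle on the group of
symplectomorphisms is obtained by integrating the Berezin cocycle
over the manifold. For surfaces of genus $\ge3$ it is shown there to
have no measurable trivializer. One would like to know all measurable
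cocycles on such a group, and to have a test for their triviality.
We reduce both questions, in every degree, to the cohomology of the
Lie algebra and the topology of the group.

\SS

{\bf\punct Preliminaries. Measurable and smooth cohomology.}
Let $G$ be a Fr\'echet--Lie group with unit $e$ and Lie algebra $\g$.
Let $A$ be $\R$ or $\T=\R/\Z$. A {\it $k$-cochain} is a function
$c:G^{k+1}\to A$ such that $c(gx_0,\dots,gx_k)=c(x_0,\dots,x_k)$ for
all $g$. Its coboundary is
$$
\delta c(x_0,\dots,x_{k+1})=\sum_i(-1)^i
c(x_0,\dots,\widehat x_i,\dots,x_{k+1}).
$$
For a 2-cocycle, $(g,h)\mapsto c(e,g,gh)$ is the usual cocycle of a
central extension. The word {\it measurable} always means Borel.
We write $H^k_\mes(G,A)$ for the cohomology of measurable cochains
and $H^k_\sm(G,\R)$ for the cohomology of $C^\infty$-cochains.
No boundedness or integrability is assumed.

Let $U$ be a neighborhood of $e$. A tuple $x=(x_0,\dots,x_k)$ is
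{\it $U$-small} if $x_i^{-1}x_j\in U$ for all $i$, $j$. Two cochains
have the same {\it germ} if they agree on $U$-small tuples for some
$U$. Denote by $\Ger^*(G)$ the complex of germs of real measurable
cochains.

Denote by $C^*(\g)$ the complex of continuous alternating forms on
$\g$, and by $H^*(\g)$ its cohomology. An element $\psi\in C^k(\g)$
is a left invariant differential form on $G$. Its integral over the
simplex spanned by a small tuple (see \ref{ss:simplices}) is a smooth
germ $I^*\psi$. This gives a map of complexes
$$
I^*:C^*(\g)\to\Ger^*(G).
$$

{\bf\punct Groups of diffeomorphisms. Notation.}
Let $M$ be a closed connected manifold. We consider the following
groups of $C^\infty$-diffeomorphisms:

--- $\Symp(M)$, the group of symplectomorphisms of a symplectic form
$\omega$;

--- $\Ham(M)$, the group of Hamiltonian diffeomorphisms, with Lie
algebra $\ham(M)$;

--- $\SDiff(M)$, the group preserving a volume form;

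--- $\Diff(M)$, the group of all diffeomorphisms.

These Lie groups and their identity components are called
{\it classical}.

\SS

{\bf\punct The comparison theorem.}

\begin{theorem}
\label{th:main}
For a classical group $G$ and every $k$, the natural map
$$
H^k_\sm(G,\R)\to H^k_\mes(G,\R)
$$
is an isomorphism.
\end{theorem}

Thus every measurable cocycle is cohomologous to a smooth one, and a
smooth cocycle that has a measurable trivializer has a smooth
trivializer. The theorem is deduced from its local form.

\begin{theorem}
\label{th:local}
Let $G$ be a classical group.

a) The map $I^*$ induces an isomorphism $H^k(\g)\to H^k(\Ger^*(G))$
for every $k$.

b) Every measurable cocycle on $G$ with values in $\R$ or $\T$ is
cohomologous to a measurable cocycle whose germ is smooth.
\end{theorem}

\begin{corollary}
\label{cor:vanEst}
Let $G$ be a connected classical group, and let $H_q(G)$ be the real
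singular homology of the space $G$. There is a spectral sequence
$$
E_2^{p,q}=\Hom\bigl(H_q(G),H^p_\mes(G,\R)\bigr)
\ \Longrightarrow\ H^{p+q}(\g).
$$
In particular, if $G$ is contractible, then
$H^k_\mes(G,\R)\simeq H^k(\g)$ for all $k$.
\end{corollary}

{\sc Examples.} a) For a surface $\Sigma$ of genus $\ge2$, the group
$\Ham(\Sigma)$ and the identity components of $\Symp(\Sigma)$ and
$\Diff(\Sigma)$ are contractible; this follows from \cite{EE} and
Moser's theorem. So their measurable cohomology is the Gelfand--Fuks
cohomology of the Lie algebra. In the last case it is finite
dimensional in each degree and is computed in \cite{BS}.

b) The smooth cohomology of the group of orientation preserving
diffeomorphisms of the circle is generated by the Euler class and the
Bott--Virasoro class, with zero product; see \cite{Hae}, \cite{Fuk}.
Hence this group has no other measurable classes in any degree.

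\SS

{\bf\punct Classification of central extensions.}
Let $\dim M=2n$. Janssens and Vizman \cite{JV} proved that $\ham(M)$
is perfect and that $H^2(\ham(M))\simeq H^1(M,\R)$. The class of a
closed 1-form $a$ corresponds to the {\it Roger cocycle}
$$
\psi_a(X_f,X_h)=\int_M f\,a(X_h)\,\omega^n/n!.
$$

\begin{theorem}
\label{th:ham}
The group $H^2_\mes(\Ham(M),\T)$ coincides with the group of classes
of Lie central extensions of $\Ham(M)$ by $\T$. There is an exact
sequence
$$
0\to\Hom\bigl(\pi_1(\Ham(M)),\T\bigr)\to H^2_\mes(\Ham(M),\T)
\to H^1(M,\R).
$$
The image of the last map consists of the classes $[a]$ for which the
left invariant form $\psi_a$ has integer periods on $\pi_2(\Ham(M))$.
\end{theorem}

In particular, if $H^1(M,\R)=0$, then all measurable central
extensions of $\Ham(M)$ by $\T$ come from its universal covering.

Now let $\Sigma$ be a closed surface of genus $\ge3$. Two classes in
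$H^2_\mes(\Symp(\Sigma),\R)$ are known. The first is the pull-back
of the Harer class \cite{Har} of the mapping class group. For the
second, the flux homomorphism extends to a crossed homomorphism
$\Symp(\Sigma)\to H^1(\Sigma,\R)$, see \cite{KM1}. Its square with
respect to the intersection form is the {\it Kotschick--Morita class}.

\begin{theorem}
\label{th:surface}
The Harer class and the Kotschick--Morita class form a basis of
$H^2_\mes(\Symp(\Sigma),\R)$.
\end{theorem}

So the class constructed in \cite{Ner} is a linear combination of
these two.

\SS

{\bf\punct Some discussion.}

a) For finite dimensional Lie groups, Theorem \ref{th:main} is the
outcome of the work of van Est \cite{vE}, Hochschild and Mostow
\cite{HM}, Moore \cite{Moo}, Wigner \cite{Wig}, and Austin and Moore
\cite{AM}. It rests on convolution with the Haar measure. For general
Polish groups, Brown \cite{Bro} showed that $H^2_\mes$ classifies
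topological extensions. For groups of diffeomorphisms, the van Est
theory was developed in \cite{Bot}, \cite{Hae}, \cite{BT}; see also
\cite{HD}. Smooth central extensions are described in \cite{Nee},
\cite{JV}. I know of no earlier comparison of measurable and smooth
cohomology for these groups, even in degree 2.

b) The idea of replacing the Haar measure on a group of
diffeomorphisms by a quasi-invariant measure is due to Shavgulidze
\cite{Sha}. Shimomura \cite{Shi} used it to construct smooth vectors.
Those measures live on diffeomorphisms of finite smoothness, where our
cocycles are not defined. We use measures on $G$ itself. Each of them
is differentiable only along a part of $\g$, so we work with a whole
family and glue the results by a \v Cech argument. Baire category
appears in this subject in \cite{Bro}, where the idea is credited to
Wigner.

c) Cocycles obtained by integration over $M$ or over its configuration
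spaces, as in \cite{Ner}, \cite{Rez}, \cite{GG}, are measurable.
By Theorem \ref{th:main}, such constructions never lead outside the
smooth cohomology.

d) Measurability cannot be omitted: $\Symp(\Sigma)$ has many
discontinuous classes \cite{KM2}. We do not compute the cohomology of
the abstract group. In particular, we do not settle whether the
Gelfand--Kalinin--Fuks class is nonzero on foliations, see \cite{KM3}.
For continuous cochains, Theorem \ref{th:main} shows only that
$H^k_\sm$ is a direct summand of their cohomology. Noncompact
manifolds are not considered.

\SS

{\bf\punct Structure of the paper.}
The measures are constructed in Section 2. Theorem \ref{th:local} is
proved in Section 3, and the remaining statements in Section 4.

\section{Differentiable measures on the group}

{\bf\punct Groups of Sobolev type.}
Recall that a Lie group $G$ is {\it regular} if the equation
$g'(t)=\xi(t)g(t)$, $g(0)=e$, is solvable for each
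$\xi\in C^\infty([0,1],\g)$, and $\mathrm{evol}(\xi):=g(1)$ depends
smoothly on $\xi$. In such a group,
\begin{equation}
\exp(-v)\,\partial_a\exp(v)=\int_0^1\Ad(e^{-\tau v})a\,d\tau,
\qquad v,a\in\g,
\label{eq:dexp}
\end{equation}
see \cite{KrM}, \S38.

We say that a second countable regular Fr\'echet--Lie group has
{\it Sobolev type} if the following holds. The space $\g$ is the space
of smooth vectors of a self-adjoint operator $\Lambda\ge1$ with
discrete spectrum in a real Hilbert space. Put
$\la X,Y\ra_s=\la\Lambda^sX,\Lambda^sY\ra$, and let $|X|_s$ be the
corresponding norm. For some integer $m$, the number of eigenvalues
$\le\lambda$ is at most $C\lambda^m$, and for $s=0,1,2,\dots$
\begin{align}
|[X,Y]|_s&\le C_s\bigl(|X|_{s+m}|Y|_m+|X|_m|Y|_{s+m}\bigr),
\label{eq:T1}\\
|\la[X,Y],Y\ra_s|&\le C_s\bigl(|X|_m|Y|_s+|X|_{s+m}|Y|_0\bigr)|Y|_s.
\label{eq:T2}
\end{align}
Such a group is Polish and admits smooth partitions of unity
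(\cite{KrM}, \S16).

\begin{lemma}
Classical groups have Sobolev type.
\end{lemma}

{\sc Proof.} For regularity see \cite{KrM}, \S43. Identify $\g$ with
the space of closed 1-forms, exact 1-forms, closed
$(\dim M-1)$-forms, or vector fields, respectively. Take
$\Lambda=1+\Delta$, where $\Delta$ is the Hodge Laplacian on forms or
the Bochner Laplacian on vector fields. Then $|\cdot|_s$ is the
$H^{2s}$-norm, and $\mathrm{ad}\,X$ is the Lie derivative $L_X$ up to
sign. Let $m=\dim M+1$. The eigenvalue bound is Weyl's law, and
(\ref{eq:T1}) is the usual estimate for products.

For (\ref{eq:T2}), write $\Lambda^sL_X=L_X\Lambda^s+[\Lambda^s,L_X]$.
The operator $L_X+L_X^*$ has order zero and norm $\le C\|X\|_{C^1}$.
The principal symbol of $\Lambda$ is scalar, so $[\Lambda^s,L_X]Y$ is
a sum of terms $\nabla^aX\cdot\nabla^bY$ with $b\le2s$ and
$a+b\le2s+1$. By the Sobolev inequality, such a term has $L^2$-norm at
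most $C_s|X|_{m+s-b/2}|Y|_{b/2}$. By logarithmic convexity of the
norms, this is at most $C_s(|X|_m|Y|_s+|X|_{s+m}|Y|_0)$. \kv

\SS

From now on $G$ is any group of Sobolev type. Theorems \ref{th:main},
\ref{th:local} and Corollary \ref{cor:vanEst} are proved in this
generality.

\SS

{\bf\punct Small parameters.\label{ss:small}}
A {\it parameter} is a sequence $\sigma=(\sigma_0,\sigma_1,\dots)$ with
$\sigma_0=1$ and $0<\sigma_s\le1/s!$. We write $\sigma\le\epsilon$ if
$\sigma_s\le\epsilon_s$ for all $s$. The words {\it for small}
$\sigma$ mean: for all $\sigma\le\epsilon$, where $\epsilon$ is some
parameter (a {\it threshold}). We use two simple facts.

\SS

A. For any sequence $M_s\ge0$, the series $\sum\sigma_sM_s$ converges
for small $\sigma$. The threshold
$\epsilon_s=\min\bigl(1/s!,\,2^{-s}/(1+M_s)\bigr)$, $s\ge1$, depends
measurably on the sequence.

\SS

B. One threshold suffices for countably many sequences
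$M^1,M^2,\dots$. Indeed, apply A to $\max_{l\le s}M^l_s$.

\SS

{\bf\punct Formulation of the statement.}
We write $\|\nu\|$ for the total variation of a signed measure on $G$,
and $g\nu$ for its left translate. A {\it cube} is a smooth map
$\gamma:[0,1]^q\to G$. Its {\it velocities} are
$\gamma^{-1}\partial\gamma/\partial t_a\in\g$, $a=1,\dots,q$.

\begin{proposition}
\label{pr:measures}
Let $U$ be a neighborhood of $e$. There exist continuous norms
$p_0,p_1,\dots$ on $\g$, probability measures $\mu_\sigma$ with
compact supports in $U$, and signed measures $D\mu_\sigma(X)$, defined
and linear on the space of $X\in\g$ with
$$
\|X\|_\sigma:=\sum\nolimits_s\sigma_sp_s(X)<\infty,
$$
that have the following properties.

a) $D\mu_\sigma(X)$ is absolutely continuous with respect to
$\mu_\sigma$, and $\|D\mu_\sigma(X)\|\le\|X\|_\sigma$. Both measures
depend measurably on $(\sigma,X)$.

b) For each smooth function $F$ on $G$,
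$$
\int\frac d{dt}\Big|_{t=0}F(\exp(tX)f)\,d\mu_\sigma(f)
=\int F\,d\bigl(D\mu_\sigma(X)\bigr).
$$

c) Let $\gamma$ be a cube with velocities $Y_a(t)$, and let
$\sum_s\sigma_s\max_{a,t}p_s(Y_a(t))<\infty$. Then
$t\mapsto\gamma(t)\mu_\sigma$ is of class $C^1$ in the total variation
norm, with partial derivatives $\gamma(t)D\mu_\sigma(Y_a(t))$.
\end{proposition}

It is essential below that the norms $p_s$ do not depend on $\sigma$.

\SS

{\bf\punct The main estimate.}
Put $\lambda_j=2^j$. Let $V_j\subset\g$ be spanned by the eigenvectors
of $\Lambda$ with eigenvalues $\le\lambda_j$, and let $P_j$ be the
orthogonal projection to $V_j$. Take vectors $v_j\in V_j$, $j\ge1$.
For $X\in\g$ define $X_1=X$ and
\begin{equation}
X_{j+1}=\Ad(e^{-v_j})X_j-\int_0^1\Ad(e^{-\tau v_j})P_jX_j\,d\tau.
\label{eq:rec}
\end{equation}
By (\ref{eq:dexp}), this means that
\begin{equation}
X_j\cdot\exp(v_j)=\partial_{P_jX_j}\exp(v_j)+\exp(v_j)\cdot X_{j+1}.
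\label{eq:push}
\end{equation}
So the low frequencies of $X_j$ are absorbed by a change of $v_j$, and
the remainder passes to the right.

\begin{lemma}
\label{l:estimate}
If $|v_j|_0\le\lambda_j^{-2m-1}$ for all $j$, then
$$
|X_j|_s\le C_s|X|_s,\qquad |X_j|_0\le C_s\lambda_j^{-s}|X|_s,
$$
where $C_s$ does not depend on $j$, $X$ or the vectors $v_j$.
\end{lemma}

{\sc Proof.} Fix $j$, omit it from the notation, and put
$N_s(Y)=|Y|_s+\lambda^s|Y|_0$. The curve $y(\tau)=\Ad(e^{-\tau v})Y$
satisfies $y'=-[v,y]$. Since $|v|_r\le\lambda^{r-2m-1}$, inequality
(\ref{eq:T2}) gives
$$
\Bigl|\frac d{d\tau}|y|_s\Bigr|\le C_s\lambda^{-1}N_s(y).
$$
Together with the case $s=0$, this gives
$|\frac d{d\tau}N_s(y)|\le C_s\lambda^{-1}N_s(y)$. By the Gronwall
lemma, for $0\le\tau\le1$ we get $N_s(y(\tau))\le C_sN_s(Y)$ and
\begin{equation}
|y(\tau)|_s\le|Y|_s+C_s\lambda^{-1}N_s(Y).
\label{eq:Ad}
\end{equation}

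Now write $X_j=a+b$, where $a=P_jX_j$. Then
$$
X_{j+1}=\Ad(e^{-v})b-\int_0^1\!\!\int_\tau^1
\Ad(e^{-uv})[v,a]\,du\,d\tau.
$$
By (\ref{eq:T1}), $N_s([v,a])\le C_s\lambda^{s-1}|X_j|_0$. Hence the
$N_s$-norm of the double integral is at most
$C_s\lambda^{-1}N_s(X_j)$. Also $|b|_s\le|X_j|_s$ and
$\lambda^s|b|_0\le|X_j|_s$. Apply (\ref{eq:Ad}) to $b$ with the
indices $s$ and $0$. We obtain
$$
\max\bigl(|X_{j+1}|_s,\ \lambda_j^s|X_{j+1}|_0\bigr)
\le|X_j|_s+C_s\lambda_j^{-1}\bigl(|X_j|_s+\lambda_j^s|X_j|_0\bigr).
$$
Put $E_j=\max(|X_j|_s,\lambda_{j-1}^s|X_j|_0)$. Then $E_1=|X|_s$ and,
with a larger constant, $E_{j+1}\le(1+C_s2^{-j})E_j$. The product of
these factors converges. \kv

\SS

By the inequality $|X_j|_s^2\le|X_j|_0|X_j|_{2s}$, the lemma implies
that $X_j\to0$ in $\g$, uniformly in the vectors $v_j$.

\SS

{\bf\punct Construction of the measures.}
Take a large integer $R$ and a small $\eta>0$, and put
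$$
w_\sigma(\lambda)=\sum\nolimits_s\sigma_s\lambda^s,\qquad
a_j=\frac{\eta\,\lambda_j^{-R}}{w_\sigma(\lambda_j)}.
$$
The numbers $a_j$ decrease faster than any power of $\lambda_j$, and
$a_j\le\eta\lambda_j^{-R}$ for all $\sigma$. Fix an orthonormal
eigenbasis of $\Lambda$. Let $Q_\sigma$ be the compact set of sequences
$v=(v_j)$ such that all coordinates of $v_j\in V_j$ lie in
$[-a_j,a_j]$. Then $|v_j|_s\le C\lambda_j^{s+m}a_j$.

Choose $\beta\in C^\infty_c(0,1)$ with integral 1, and put
$$
\xi_v(t)=\sum\nolimits_j2^j\beta(2^jt-1)\,v_j,\qquad
f(v)=\mathrm{evol}(\xi_v).
$$
The map $v\mapsto\xi_v$ is continuous from $Q_\sigma$ to
$C^\infty([0,1],\g)$. Hence $f$ is continuous, and
$$
f_J(v):=f(v_1,\dots,v_J,0,0,\dots)=\exp(v_1)\cdots\exp(v_J)
$$
converges to $f(v)$ uniformly on $Q_\sigma$. A neighborhood of zero in
$C^\infty([0,1],\g)$ involves only finitely many seminorms. So we can
choose $R$ and $\eta$, independently of $\sigma$, such that
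$f(Q_\sigma)\subset U$ and $|v_j|_0\le\lambda_j^{-2m-1}$ on $Q_\sigma$.

Fix a smooth probability density $\rho$ on $\R$ that is positive
exactly on $(-1,1)$. Let $\rho_j$ be the density on $V_j$ for which the
coordinates are independent with densities $a_j^{-1}\rho(u/a_j)$. Let
$\mathbf P$ be the product of these measures on $Q_\sigma$. We put
$$
\mu_\sigma=f_*\mathbf P,\qquad
D\mu_\sigma(X)=f_*\Bigl(\sum\nolimits_j\ell_j\cdot\mathbf P\Bigr),
\qquad
\ell_j=-\frac{\partial_{P_jX_j}\rho_j}{\rho_j}(v_j),
$$
where $X_j$ is given by (\ref{eq:rec}).

\SS

{\bf\punct Proof of Proposition \ref{pr:measures}.}
a) Put $N=m+R+1$. Apply Lemma \ref{l:estimate} with the index $s+N$ to
the $s$-th term of $w_\sigma$:
\begin{align*}
\sum_j\int|\ell_j|\,d\mathbf P
&\le C\sum_j\lambda_j^{m+R}\sum_s\sigma_s\lambda_j^s\,\sup_v|X_j|_0\\
&\le C\sum_j\lambda_j^{-1}\sum_s\sigma_sC_{s+N}|X|_{s+N}.
\end{align*}
So we can take for $p_s$ a multiple of $|\cdot|_{s+N}$. After the
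substitution $v_j=a_ju_j$, the law of $u$ does not depend on $\sigma$,
and $f$, $\ell_j$ are measurable functions of $(\sigma,u,X)$. This
gives the measurability.

b) Iterating (\ref{eq:push}), we get
$$
\frac d{dt}\Big|_{t=0}F(\exp(tX)f_J)
=\sum_{j\le J}\partial_{P_jX_j}(F\circ f_J)
+\frac d{dt}\Big|_{t=0}F(f_J\exp(tX_{J+1})),
$$
where the $j$-th derivative is taken in the variable $v_j$. The vector
$X_j$ depends only on $v_1,\dots,v_{j-1}$. Therefore integration by
parts turns the integral of the $j$-th summand into
$\int(F\circ f_J)\,\ell_j\,d\mathbf P$. Let $J\to\infty$. The last
term tends to zero uniformly, since $f_J$ stays in the compact set
$f(Q_\sigma)$ and $X_{J+1}\to0$. This proves b).

c) By b), the formula for the partial derivatives holds after pairing
with any bounded smooth function. Such functions determine the total
variation, so $t\mapsto\gamma(t)\mu_\sigma$ is Lipschitz. It follows
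that $t\mapsto\gamma(t)(\phi\mu_\sigma)$ is norm continuous for bounded
continuous $\phi$, and then for all $\phi\in L^1(\mu_\sigma)$. The map
$t\mapsto Y_a(t)$ is continuous for $\|\cdot\|_\sigma$ by dominated
convergence. Hence $\gamma(t)D\mu_\sigma(Y_a(t))$ is norm continuous
in $t$, and so it is the derivative in the norm sense. \kv

\section{Germs of cocycles}

{\bf\punct Simplices and chains of the Lie algebra.\label{ss:simplices}}
Take a chart $\chi$ from a neighborhood of $e$ onto a convex subset of
$\g$, with $\chi(e)=0$ and $d\chi(e)=1$. Put
$\kappa_t(g)=\chi^{-1}(t\chi(g))$. For a sufficiently small tuple
$x=(x_0,\dots,x_q)$, define a cube $\gamma_x$ and a family of
probability measures $\nu_x$ by $\gamma_{x_0}=x_0$,
$\nu_{x_0}=\delta_{x_0}$, and
\begin{align*}
\gamma_x(t_1,\dots,t_q)&=x_0\,\kappa_{t_1}
\bigl(x_0^{-1}\gamma_{x_1\dots x_q}(t_2,\dots,t_q)\bigr),\\
\nu_x(t_1,\dots,t_q)&=(1-t_1)\delta_{x_0}
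+t_1\nu_{x_1\dots x_q}(t_2,\dots,t_q).
\end{align*}
Both commute with left translations. The face $t_j=1$ corresponds to
deleting $x_{j-1}$, and the face $t_q=0$ to deleting $x_q$. On the
remaining faces, neither map depends on $t_q$. So these cubes behave as
simplices in Stokes' formula. We put $I^*\psi(x)=\int_{\gamma_x}\psi$.

Let $\xi_1,\xi_2,\dots$ be the eigenbasis of $\Lambda$. For
$\alpha=(a_1<\dots<a_q)$ put
$\xi_\alpha=\xi_{a_1}\wedge\dots\wedge\xi_{a_q}$, and let
$\la\alpha\ra$ be the largest of the corresponding eigenvalues
($\la\alpha\ra=1$ if $q=0$). A function of $\alpha$ is {\it tempered}
if it is $O(\la\alpha\ra^r)$ for some $r$. Let $L_q$ be the space of
series $\zeta=\sum\zeta_\alpha\xi_\alpha$ such that
$\sum|\zeta_\alpha|\la\alpha\ra^r<\infty$ for all $r$.

Since the number of eigenvalues grows polynomially, $L_q$ is the
completed exterior power of $\g$, and $C^q(\g)$ is the space of
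tempered functions. The differential $d$ of $C^*(\g)$ is dual to a
continuous boundary operator $\partial:L_q\to L_{q-1}$. For a cube with
velocities $Y_a$, put
$$
I(\gamma)=\int_{[0,1]^q}Y_1\wedge\dots\wedge Y_q\,dt\in L_q.
$$
Then $\int_\gamma\psi=\psi(I(\gamma))$, and
$\partial I(\gamma)=I(\partial\gamma)$ by Stokes' formula.

\SS

{\bf\punct Reduction to bounded cochains.}

\begin{lemma}
\label{l:baire}
Let $k\ge1$.

a) Let $c$ be a measurable $k$-cocycle, or a germ of a $k$-cocycle,
with values in $\R$ or $\T$, and let $\epsilon>0$. Then $c$ is
cohomologous to a cocycle whose values on small tuples are within
$\epsilon$ of zero.

b) If a bounded germ in $\Ger^{k+1}(G)$ is a coboundary, then it is the
coboundary of a bounded germ.
\end{lemma}

{\sc Proof.} Let $b$ be any measurable $k$-cochain (a germ is extended
by zero), and let $W$ be a neighborhood of $e$. The restriction of $b$
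to some $G$-invariant comeager Borel set $\Omega_k\subset G^{k+1}$ is
continuous. Choose $(u_0,\dots,u_k)\in\Omega_k\cap W^{k+1}$ and an open
neighborhood $V$ of $e$ such that $Vu_j\subset W$ and the oscillation
of $b$ on $\Omega_k\cap\prod_jV^2u_j$ is less than $\epsilon/(k+1)!$.

For $j<k$, let $\Omega_j\subset G^{j+1}$ consist of the tuples $y$ such
that $(y,h)\in\Omega_{j+1}$ for a comeager set of $h$. These sets are
invariant, Borel and comeager (\cite{Kec}, 16.1 and 8.41). In
particular, $\Omega_0=G$.

By induction on $j\le k$, assign to each tuple $x=(x_0,\dots,x_j)$ a
point $h(x)\in x_0Vu_j$ such that
$$
(h(y^0),\dots,h(y^j))\in\Omega_j
$$
for every flag of faces $y^0\subset\dots\subset y^j=x$. There are
finitely many flags, so the admissible points form a comeager subset of
$x_0Vu_j$. A Borel set with nonmeager sections has a Borel
uniformization (\cite{Kec}, 18.6). Hence $h$ can be chosen measurable
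for $x_0=e$, and we extend it equivariantly. For $j>k$ put $h(x)=x_0$.

Let $\Phi$ be the barycentric subdivision of tuples with the
barycenters $h(y)$. It is an equivariant chain map. The usual cone
construction gives a homotopy $\Phi-1=\partial T+T\partial$. The chain
$T(x)$ has a bounded number of terms in each degree, and their vertices
lie in $\bigcup x_iW$.

If $x$ is a $V$-small $k$-simplex, then all $(k+1)!$ terms of
$x_0^{-1}\Phi(x)$ lie in $\Omega_k\cap\prod V^2u_j$. Half of them have
the sign minus. Hence $\Phi^*b(x)$ is within $\epsilon$ of zero.

For a), take $b=c$; then $\Phi^*c-c=\delta T^*c$. For b), let
$\delta b=c$. Then $\Phi^*b-T^*c=b+\delta T^*b$ is bounded on small
tuples and has coboundary $c$. In the case of germs, $W$ is taken so
small that only tuples on which the hypotheses hold are involved. \kv

\SS

The alternation of real cochains is a chain map homotopic to the
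identity. Both it and the homotopy preserve measurability, boundedness
and smoothness of germs. So we may assume that cochains are
alternating.

\SS

{\bf\punct Two double complexes.}
Let $\bs=(\sigma^0,\dots,\sigma^i)$ be a list of parameters. We call it
small if all its entries are small. Put
$\bar\sigma_s=\sigma^0_s+\dots+\sigma^i_s$.

Let $\cA^{i,q}$ be the space of families of numbers $\psi_\bs(\alpha)$,
where $\alpha$ has length $q$, that are defined for small $\bs$, are
measurable in $\bs$, and satisfy
\begin{equation}
|\psi_\bs(\alpha)|\le\sum\nolimits_s\bar\sigma_sB_s(\alpha)
\label{eq:control}
\end{equation}
for some sequence of tempered functions $B_s\ge0$. Families that agree
for small $\bs$ are identified.

For $\zeta\in L_q$, the series
$\psi_\bs(\zeta)=\sum\zeta_\alpha\psi_\bs(\alpha)$ converges absolutely
for small $\bs$, with a threshold depending measurably on $\zeta$.
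Put $(d\psi)_\bs(\alpha)=\psi_\bs(\partial\xi_\alpha)$. By
\ref{ss:small}.B, this is defined for all $\alpha$ at once. It satisfies
(\ref{eq:control}) with the tempered functions
$\sum_\beta|(\partial\xi_\alpha)_\beta|\,B_s(\beta)$. By absolute
convergence, $(d\psi)_\bs(\zeta)=\psi_\bs(\partial\zeta)$ for each
$\zeta$ and small $\bs$, and $d^2=0$.

Let $\cB^{i,q}$ be the space of measurable functions $b_\bs(x)$ of
$\bs$ and of a small tuple $x=(x_0,\dots,x_q)$, left invariant in $x$.
They are required to be defined only for
$\sigma^0,\dots,\sigma^i\le\epsilon(x)$, where the threshold
$\epsilon(x)$ is a measurable invariant function of $x$. Two functions
are identified if they agree for all sufficiently small $x$, below such
a threshold. The operator $\delta$ acts on $\cB$ in the variable $x$.

On both $\cA$ and $\cB$ we have the \v Cech differential
$\check\delta$, the alternating sum over deletions of an entry of
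$\bs$. The total differentials are $\mathcal D=\check\delta+(-1)^id$
and $\mathcal D=\check\delta+(-1)^i\delta$. The formula
$(I^*\psi)_\bs(x)=\psi_\bs(I(\gamma_x))$ defines a map of double
complexes $\cA\to\cB$. Families with $i=0$ that do not depend on the
parameter give a commutative diagram
\begin{equation}
\begin{matrix}
C^*(\g)&\longrightarrow&\Tot\cA\\
{\scriptstyle I^*}\downarrow\ \ &&\ \ \downarrow{\scriptstyle I^*}\\
\Ger^*(G)&\longrightarrow&\Tot\cB.
\end{matrix}
\label{eq:square}
\end{equation}

\begin{lemma}
\label{l:cech}
The horizontal maps in {\rm(\ref{eq:square})} induce isomorphisms in
cohomology.
\end{lemma}

{\sc Proof.} It suffices to show that, for each $q$, the sequences
$$
0\to C^q(\g)\to\cA^{0,q}\to\cA^{1,q}\to\cdots,\qquad
0\to\Ger^q(G)\to\cB^{0,q}\to\cB^{1,q}\to\cdots
$$
are exact. Let $\psi\in\cA^{i,q}$ and $\check\delta\psi=0$. For each
$\alpha$, choose a parameter $\tau(\alpha)$ below the threshold such
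that $\sum_{s\ge1}\tau_s(\alpha)B_s(\alpha)\le1$. Put
$$
\phi_{\sigma^1\dots\sigma^i}(\alpha)
=\psi_{\tau(\alpha)\,\sigma^1\dots\sigma^i}(\alpha).
$$
Then $\check\delta\phi=\psi$. If $i\ge1$, then $\phi$ satisfies
(\ref{eq:control}) with $B_0$ replaced by $2B_0+1$. If $i=0$, then
$|\phi(\alpha)|\le B_0(\alpha)+1$, so $\phi\in C^q(\g)$.

For $b\in\cB^{i,q}$ with $\check\delta b=0$, the same argument works
with $b_{\epsilon(x)\,\sigma^1\dots\sigma^i}(x)$. \kv

\SS

{\bf\punct Differential forms associated with a cochain.}
Let $c$ be a bounded alternating measurable $k$-cochain on $G$.
Integration against $\nu_0\times\dots\times\nu_k$ extends it to a
bounded multilinear form $c(\nu_0,\dots,\nu_k)$ on signed measures.
Let $Y$ be a product of simplices and segments, and let $\nu$ be a
$C^1$-map from $Y$ to probability measures. Define a $k$-form on $Y$ by
$$
c[\nu](Z_1,\dots,Z_k)=k!\;c(\nu,\partial_{Z_1}\nu,\dots,
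\partial_{Z_k}\nu).
$$
It has two properties. First,
\begin{equation}
\int_{[0,1]^k}c[\nu_x]=c(x).
\label{eq:affine}
\end{equation}
Indeed, $\nu_x$ maps the cube with degree one onto the affine simplex
with vertices $\delta_{x_j}$, where the form equals
$k!\,c(x)\,du_1\dots du_k$ in barycentric coordinates. Second, if
$\dim Y=k+1$, then
\begin{equation}
\int_{\partial Y}c[\nu]=\int_Y(\delta c)[\nu].
\label{eq:stokes}
\end{equation}
Indeed, let $\nu$ be smooth, with values in measures of mass 1. The
derivatives of $\nu$ have mass 0, so both $d(c[\nu])$ and
$(\delta c)[\nu]$ equal
$(k+1)!\,c(\partial_{Z_0}\nu,\dots,\partial_{Z_k}\nu)$. The general case
follows by $C^1$-approximation.

Now fix $U$ and take the measures of Proposition \ref{pr:measures}.
For a list $\bs$ and a point $u$ of the simplex $\Delta^i$, put
$\mu^l=\mu_{\sigma^l}$, $\mu_u=\sum u_l\mu^l$ and
$D\mu_u=\sum u_lD\mu^l$. For $i+q=k$, define
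\begin{multline}
\Psi(c)_\bs(X_1,\dots,X_q)=\\
=k!\int_{\Delta^i}c\bigl(\mu_u,\,\mu^1-\mu^0,\dots,\mu^i-\mu^0,\,
D\mu_u(X_1),\dots,D\mu_u(X_q)\bigr)\,du.
\label{eq:Psi}
\end{multline}
This depends only on the restriction of $c$ to $U^{k+1}$.

\begin{lemma}
\label{l:Psi}
We have $\Psi(c)\in\Tot^k\cA$ and
$\mathcal D\Psi(c)=\Psi(\delta c)$. For each $q$-dimensional cube
$\gamma$ and small $\bs$,
\begin{equation}
\Psi(c)_\bs(I(\gamma))=\int_{\Delta^i\times[0,1]^q}c[\gamma(t)\mu_u].
\label{eq:PsiI}
\end{equation}
\end{lemma}

{\sc Proof.} By Proposition \ref{pr:measures}.a,
$$
|\Psi(c)_\bs(\xi_\alpha)|\le
C\Bigl(\sum\nolimits_s\bar\sigma_s\max_{a\in\alpha}p_s(\xi_a)\Bigr)^q.
$$
Since $\sum_s\bar\sigma_s\le3(i+1)$, the H\"older inequality gives
(\ref{eq:control}) with
$B_s(\alpha)=C\max_{a\in\alpha}p_s(\xi_a)^q$. For $q=0$ the family is
simply bounded.

Formula (\ref{eq:PsiI}) follows from Proposition \ref{pr:measures}.c
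and the invariance of $c$, after expanding the velocities of $\gamma$
in the basis $\xi_a$. All that is required of $\bs$ here is convergence
of finitely many series $\sum\bar\sigma_sM_s$, where $M_s$ is the
maximum over $\gamma$ of a continuous expression in the velocities.

Apply (\ref{eq:stokes}) to $\gamma(t)\mu_u$ on
$\Delta^i\times[0,1]^q$, where now $i+q=k+1$. It shows that
$\mathcal D\Psi(c)-\Psi(\delta c)$ vanishes on $I(\gamma)$. Take
$$
\gamma(t)=\exp(ht_1\xi_{a_1})\cdots\exp(ht_q\xi_{a_q}),\qquad 0<h\le1.
$$
Then $h^{-q}I(\gamma)$ is bounded in $L_q$ and tends to $\xi_\alpha$ as
$h\to0$. For a fixed $\alpha$, the numbers $M_s$ can be chosen
independent of $h$. By \ref{ss:small}.B, one threshold serves all
$\alpha$ and $h$. By dominated convergence,
$\mathcal D\Psi(c)-\Psi(\delta c)$ vanishes on every $\xi_\alpha$. \kv

\SS

{\bf\punct Surjectivity of $I^*$.\label{ss:surj}}
In degree 0 there is nothing to prove. Take a class of degree $k\ge1$
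in the cohomology of $\Ger^*(G)$. By Lemma \ref{l:baire}, it is
represented by a bounded alternating cochain $c$ such that
$\delta c=0$ on $U_0$-small tuples, for some $U_0$. Choose a symmetric
neighborhood $U$ with $U^3\subset U_0$, and use it to define $\Psi$.
Then $\mathcal D\Psi(c)=\Psi(\delta c)=0$. By Lemma \ref{l:cech},
$\Psi(c)$ is cohomologous in $\Tot\cA$ to a cocycle $\psi\in C^k(\g)$.

For a small tuple $x$ and a list $\bs$, consider the family of measures
$$
\nu(r,u,t)=(1-r)\,\nu_x(t)+r\,\gamma_x(t)\mu_u
\qquad\text{on }\ Y=[0,1]\times\Delta^i\times[0,1]^q.
$$
It is of class $C^1$ when $\bs$ lies below a threshold that depends
measurably on $x$. For $i+q=k-1$ put $h_\bs(x)=\int_Yc[\nu]$. This
function is measurable by Proposition \ref{pr:measures}.a and the
Fubini theorem, so $h\in\Tot^{k-1}\cB$.

Now let $i+q=k$. At each point of $Y$, the measure $\nu$ and its
derivatives are carried by $\{x_0,\dots,x_q\}\cup\gamma_x(t)U$. If $x$
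is sufficiently small, all tuples from this set are $U_0$-small. Hence
$(\delta c)[\nu]=0$, and the integral of $c[\nu]$ over $\partial Y$
vanishes.

By (\ref{eq:PsiI}), the face $r=1$ contributes $(I^*\Psi(c))_\bs(x)$.
On the face $r=0$ the family does not depend on $u$. So the integral
over this face is zero for $i>0$, and is $c(x)$ for $i=0$ by
(\ref{eq:affine}). The other faces give $\mathcal Dh$. Thus
$$
I^*\Psi(c)-c=\mathcal Dh.
$$
So $c$ and $I^*\psi$ are cohomologous in $\Tot\cB$. By Lemma
\ref{l:cech}, they are cohomologous in $\Ger^*(G)$.

\SS

{\bf\punct Injectivity of $I^*$.}
Recall the map from Alexander--Spanier cochains to differential forms.
To a smooth function $F(y_0,\dots,y_k)$, defined near the diagonal of a
power of a manifold, it assigns the restriction of
$d_{y_1}\wedge\dots\wedge d_{y_k}F$ to the diagonal. It takes $\delta$
to $d$. For a smooth germ $c$ on $G$, it gives an invariant form
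$\Lie(c)\in C^k(\g)$. In the chart $\chi$, the cube $\gamma_x$ is an
affine simplex up to terms of second order. Hence
$$
\Lie(I^*\psi)=\psi.
$$
The injectivity now follows from the next lemma.

\begin{lemma}
\label{l:inj}
Let $c$ be a smooth germ, and let $c=\delta b$ for a measurable germ
$b$. Then $\Lie(c)$ is a coboundary in $C^*(\g)$.
\end{lemma}

{\sc Proof.} Let $k$ be the degree of $c$. We may assume that $c$ and
$b$ are alternating. We may also assume that $b$ is bounded: for
$k\ge2$ this is Lemma \ref{l:baire}.b, and for $k=1$ the cochain $b$ is
constant. Choose an open $U$ so small that on $U^{k+1}$ the function
$c$ is smooth, $c=\delta b$, and the derivatives of $c$ of order
$\le k$ along right invariant fields $X_1,X_2,\dots$ are bounded by
$C\prod|X_j|_r$ for some $r$. This is possible because the derivatives
are continuous and multilinear. Shrinking $U$, we may suppose that the
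cocycle identity holds on $U^{k+2}$. By Lemma \ref{l:Psi},
$\Psi(c)=\mathcal D\Psi(b)$.

Add a new value $\infty$ of the parameter, with $\mu_\infty=\delta_e$.
For any list $\bs$, possibly containing $\infty$, the function
$$
F\bigl((g_0,u^0),\dots,(g_k,u^k)\bigr)
=c(g_0\mu_{u^0},\dots,g_k\mu_{u^k})
$$
is smooth near the diagonal of $(G\times\Delta^i)^{k+1}$, because the
measures have compact supports. It satisfies $\delta F=0$, and so gives
a closed invariant $k$-form on $G\times\Delta^i$. Integrating this form
over $\Delta^i$, we get an element $\Psi_\bs\in C^{k-i}(\g)$. It is
bounded by $C\prod|X_j|_r$, uniformly in $\bs$.

By Stokes' formula, $\mathcal D\Psi=0$ on all such lists. By
Proposition \ref{pr:measures}.b, $\Psi_\bs=\Psi(c)_\bs$ if $\bs$ is
small and does not contain $\infty$. Also $\Psi_\infty=\Lie(c)$. Put
$\theta_\bs=\Psi_{\infty\,\bs}$; then $\theta\in\Tot^{k-1}\cA$. The
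equation $\mathcal D\Psi=0$ on the lists $(\infty,\bs)$ reads
$$
\Psi(c)-\Lie(c)=\mathcal D\theta.
$$
So $\Lie(c)$ is a coboundary in $\Tot\cA$, and it remains to apply
Lemma \ref{l:cech}. \kv

\SS

{\bf\punct End of the proof of Theorem \ref{th:local}.}
Statement a) is proved. Let $c$ be a measurable $k$-cocycle on $G$,
$k\ge1$. By Lemma \ref{l:baire}, we may assume that its values on small
tuples are within $1/(2k+4)$ of zero. If $A=\T$, then the real lift of
these values is again a germ of a cocycle. By a), the real germ equals
$I^*\psi+\delta b$. Extend $b$ by zero to all tuples. Then the cocycle
$c-\delta b$ has a smooth germ. \kv

\section{Global cohomology and central extensions}

{\bf\punct Connected groups.}
Here we adapt the double complex of van Est. Let $G$ be connected.

Let $K_\sm^{p,q}$ be the space of smooth $q$-forms on $G$ that depend
smoothly on $y\in G^{p+1}$ and are invariant under simultaneous left
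translations. Let $K_\mes^{p,q}$ be the space of invariant measurable
functions of $y\in G^{p+1}$ and a $U$-small tuple $x=(x_0,\dots,x_q)$,
in the direct limit over $U$. These are double complexes. Integration
over $\gamma_x$ gives a map $K_\sm\to K_\mes$.

Both complexes are exact in the $y$-direction for $p>0$. A homotopy is
given by substituting for $y_0$ the base point of the form, or the
point $x_0$. The kernels at $p=0$ are $C^*(\g)$ and $\Ger^*(G)$. By
Theorem \ref{th:local}.a, the map $K_\sm\to K_\mes$ induces an
isomorphism of the total cohomology, which equals $H^*(\g)$.

Next we compute the cohomology in the other direction. Put $y_0=e$, so
that the remaining $y$'s run through $G^p$. Let $E_\sm$ and $E_\mes$ be
the spaces of smooth and of measurable functions on $G^p$.

\begin{lemma}
\label{l:column}
Evaluation on cycles gives isomorphisms
$$
H^q(K_\sm^{p,*})\simeq\Hom(H_q(G),E_\sm),\qquad
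H^q(K_\mes^{p,*})\simeq\Hom(H_q(G),E_\mes).
$$
\end{lemma}

{\sc Proof.} The sheaves of forms on $G$ depending smoothly on a point
of $G^p$ are fine. By the Poincar\'e lemma in convex charts, they
resolve the constant sheaf $E_\sm$. This gives the first isomorphism,
as in the de Rham theorem.

Let $N_U$ be the real chain complex of $U$-small tuples. Subdividing a
singular cycle and keeping its vertices gives a map
$H_q(G)\to H_q(N_U)$. For small $U'$, the cubes $\gamma_x$ give a map
$H_q(N_{U'})\to H_q(G)$. The space $G$ is uniformly locally
contractible. So, if $U'$ is small enough for given $U$ and $q$, the two
compositions are the identity of $H_q(G)$ and the map induced by
$N_{U'}\subset N_U$. This is the usual comparison of Vietoris and
singular homology. Hence
$$
\varinjlim\nolimits_U H^q(N_U;E_\mes)=\Hom(H_q(G),E_\mes).
$$

It remains to see that requiring joint measurability in $(y,x)$ does
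not change this limit. For any $U$, there is a measurable map
$\pi:G\to G$ with countable image such that $g^{-1}\pi(g)\in U$ for all
$g$. The operator $\pi^*$ makes every $E_\mes$-valued cochain jointly
measurable. It is homotopic to the identity by the prism operator,
which preserves joint measurability. Both operators take sufficiently
small tuples to small ones. \kv

\SS

Since $G$ is connected, translations act trivially on $H_q(G)$. Hence
the second terms of the spectral sequences of $K_\sm$ and $K_\mes$ are
$$
\Hom(H_q(G),H^p_\sm(G,\R)),\qquad\Hom(H_q(G),H^p_\mes(G,\R)).
$$
This proves Corollary \ref{cor:vanEst}.

Let $\bar H^p$ be the cohomology of the mapping cone of the inclusion
of smooth cochains on $G$ into measurable ones. Form the cone of
$K_\sm\to K_\mes$ in the $y$-direction. Its spectral sequence has
$E_2^{p,q}=\Hom(H_q(G),\bar H^p)$ and converges to zero. Suppose that
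$p$ is the least index with $\bar H^p\ne0$. The term
$E_2^{p,0}=\bar H^p$ lies in the bottom row, and all columns to its
left vanish. So it survives to $E_\infty$, a contradiction. Thus
$\bar H^*=0$, and Theorem \ref{th:main} is proved for connected groups.

\SS

{\bf\punct Disconnected groups.\label{ss:disc}}
Let $G_0$ be the identity component and $\Gamma=G/G_0$. Consider the
double complex of invariant functions on $\Gamma^{p+1}\times G^{q+1}$,
either smooth or measurable. Substitution of the component of $x_0$
contracts it in the $\Gamma$-direction. So its total cohomology is the
cohomology of $G$.

For a fixed $p$, it is a product of copies of the complex of
$G_0$-invariant functions on $G^{q+1}$. A choice of coset
representatives gives a smooth $G_0$-equivariant retraction $G\to G_0$.
By the prism homotopy, the latter complex is therefore equivalent to
the complex of cochains of $G_0$. In both theories we obtain a spectral
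sequence
\begin{equation}
H^p\bigl(\Gamma,H^q(G_0,\R)\bigr)\ \Longrightarrow\ H^{p+q}(G,\R).
\label{eq:HS}
\end{equation}
The comparison map is an isomorphism on the left side, and hence on the
right side. Theorem \ref{th:main} is proved. \kv

\SS

{\bf\punct Proof of Theorem \ref{th:ham}.}
We use two results of Neeb \cite{Nee} on a connected Lie group $G$ with
universal covering $G^\sim$.

\SS

(i) A normalized 2-cocycle that is smooth near the unit defines a Lie
central extension, in which the given section is smooth near the unit.

\SS

(ii) If $\g$ is perfect, there is an exact sequence
$$
\Hom(G^\sim,\T)\to\Hom(\pi_1(G),\T)\to\mathrm{Ext}_\Lie(G,\T)
\to H^2(\g)\to\Hom(\pi_2(G),\T),
$$
where the last map is given by periods. (For general $\g$ there is one
more obstruction, with values in the characters of $\g$.)

\SS

Let $G=\Ham(M)$. The group $G^\sim$ is perfect by Banyaga \cite{Ban},
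so the first term vanishes. In view of \cite{JV}, it remains to show
that the map
$$
\mathrm{Ext}_\Lie(G,\T)\to H^2_\mes(G,\T),
$$
given by a choice of a measurable section, is bijective.

By Theorem \ref{th:local}.b and (i), every measurable class contains a
cocycle $c$ that defines a Lie extension. The corresponding section $z$
is measurable: for fixed $g$ and small $h$, the element $z(gh)$ differs
from $z(g)z(h)$ by the value of $c$. This proves surjectivity.

Now let a Lie extension have a measurable splitting. A measurable
homomorphism of Polish groups is continuous (\cite{Kec}, 9.10). So,
near the unit, a smooth normalized cocycle $c$ of the extension is the
coboundary of a continuous cochain vanishing at the unit. Both lift to
real germs. By Lemma \ref{l:inj}, the class of the extension in
$H^2(\g)$ is zero. By (ii), the extension is induced by a character of
$\pi_1(G)$. The splitting extends this character to the perfect group
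$G^\sim$, so the character is trivial. \kv

\SS

{\bf\punct Proof of Theorem \ref{th:surface}.}
Let $G=\Symp(\Sigma)$ and $H=H^1(\Sigma,\R)\simeq H^*$. By Moser's
theorem and \cite{EE}, the group $\Gamma$ is the mapping class group
and $G_0$ is contractible. By Corollary \ref{cor:vanEst}, restriction
to germs identifies $H^q_\mes(G_0,\R)$ with $H^q(\g)$. By Lemma
\ref{l:inj}, on smooth cocycles this identification is the map $\Lie$,
so it is $\Gamma$-equivariant.

The ideal $\ham(\Sigma)\subset\g$ is perfect, with abelian quotient
$H$. Hence $H^1(\g)=H^*$, and there is an equivariant exact sequence
$$
0\to\Lambda^2H^*\to H^2(\g)\to H^2(\ham(\Sigma))\simeq H,
$$
see \cite{JV}. Consider the terms of (\ref{eq:HS}) of total degree 2.

--- $H^2(\Gamma,\R)=\R$ is spanned by the Harer class, see \cite{Har},
\cite{KS}.

--- $H^1(\Gamma,H)=0$ by Morita \cite{Mor}.

--- $H^2(\g)^\Gamma=(\Lambda^2H^*)^\Gamma=\R$, since $H^\Gamma=0$. This
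space is spanned by the intersection form.

Thus $\dim H^2_\mes(G,\R)\le2$. The Harer class is nonzero in this
space, because the only differential that could kill it starts from
$H^1(\g)^\Gamma=0$. Its restriction to $G_0$ vanishes. The
Kotschick--Morita cocycle is continuous, and its restriction to $G_0$
corresponds to a nonzero multiple of the intersection form. So the two
classes are linearly independent. \kv

\end{document}
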